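# The Guth–Katz incidence theorem in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $n$ lines, or curves of bounded degree, in $d$-dimensional space have $O(n^{d/(d-1)})$ intersection points, unless more than $n^{(j-1)/(d-1)}$ of them lie in a doubly ruled variety of some dimension $j$ and of explicitly bounded degree. The result holds for every $d$, in characteristic zero, in large characteristic, and over every prime field. Over the reals we also prove the corresponding Szemerédi–Trotter-type bound, with no $\varepsilon$-loss. The main tool is a flecnodal construction that works in any dimension and codimension.

## 1. Introduction

For a set $L$ of $n$ curves, let $P_r(L)$ be the set of points lying on at least $r$ of them. For a finite point set $P$, let $I(P,L)$ be the number of pairs $(y,\gamma)\in P\times L$ with $y\in\gamma$.

Guth and Katz [GK] proved that $n$ lines in $\mathbb R^3$, with at most $n^{1/2}$ in any plane or regulus, satisfy $|P_2(L)|=O(n^{3/2})$. Guth [G, §4] conjectured that for lines in $\mathbb C^d$ only doubly ruled varieties can obstruct the bound $O(n^{d/(d-1)})$. He noted that applications would also need at least a rough classification of these varieties. The extension to higher dimensions is also posed in [GZ2], where even $\mathbb C^4$ is left open.

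### Previous results

* **Dimension three.** Kollár [K] treated lines over general fields. Guth and Zahl [GZ1] treated curves of degree at most $e$, with obstructing surfaces of degree at most $100e^2$. Pham, Shen, Tran and Xue [PSTX] recently obtained the Guth–Katz bound for $r$-rich points of lines over general fields.
* **$\mathbb R^4$.** Guth and Zahl [GZ2] proved $|P_2(L)|=O(n^{4/3+\varepsilon})$, assuming non-concentration in varieties whose degree depends on $\varepsilon$. Sharir and Solomon [SS] bounded point–line incidences with a subpolynomial loss, testing only planes, hyperplanes and quadrics.
* **$\mathbb R^d$.** Sharir, Sheffer and Solomon [SSS] bounded $I(P,L)$ with an $\varepsilon$-loss, again testing varieties whose degree depends on $\varepsilon$. The bounds of [SS] and [SSS] do not control $P_2(L)$.
* **All dimensions and fields.** Walsh [W] proved sharp bounds in terms of
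$$\mathcal D_j=\max_{\dim V=j}\frac{|\{\gamma\in L:\gamma\subset V\}|}{\deg V}.$$
Here $V$ ranges over varieties of *every* degree. Tidor, Yu and Zakharov [TYZ, §1.2], who extend Walsh's method to flats, point out this contrast with the Guth–Katz theorem.

### New results

Fix $d\ge2$ and $e\ge1$. Let $K$ be an algebraically closed field of characteristic $p\ge0$. A *variety* is an irreducible closed subset of $K^d$. A *curve* is a one-dimensional variety of degree at most $e$. A variety is *doubly ruled* if each point of some dense open subset lies on two distinct curves contained in the variety. Put
$$c_1=1,\qquad c_j=(j-1)^2\ \ (j\ge2),\qquad E_j=j!\,(c_je)^j .$$
Call a variety of dimension $j\ge 1$ *small* if its degree is at most $E_j$.

For a set $L$ of $n\ge1$ curves and $2\le j\le d$, let $q_j$ be the largest number of curves of $L$ in a small doubly ruled variety of dimension $j$. Thus $q_d=n$. Since $E_2=2e^2$, for lines $q_2$ tests exactly planes and reguli.

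**Theorem 1.** *There is a constant $C=C(d,e)$ with the following property. Let $r\ge2$ and*
$$D=\max\Big\{1,\ \max_{2\le j\le d}(q_j/r)^{1/(j-1)}\Big\}.$$
*If $p=0$ or $p>CD$, then $|P_r(L)|\le CnD/r$. For every $p>0$, the same bound holds for $|P_r(L)\cap\mathbb F_p^d|$.*

In particular, suppose that $p=0$ or $p>Cn^{1/(d-1)}$, and that $q_j\le n^{(j-1)/(d-1)}$ for $2\le j<d$. Then
$$|P_2(L)|\le Cn^{d/(d-1)}.$$
This proves Guth's conjecture, and it bounds the degree of the obstructing varieties. The estimate is sharp: the $dN^{d-1}$ axis-parallel lines of an $N\times\dots\times N$ grid have $q_j=O(N^{j-1})$ and $N^d$ intersection points.

**Theorem 2.** *Let $K=\mathbb C$ and $\kappa\ge2$. Let $P\subset\mathbb R^d$ be finite, and suppose that any $\kappa$ distinct points of $P$ lie on at most $\mu$ common curves of $L$. Put $\theta=1-1/\kappa$ and $\alpha_j=1/(1+\theta(j-1))$. Then*
$$I(P,L)=O_{d,e,\kappa,\mu}\Big(|P|+n+\sum_{j=2}^d|P|^{\alpha_j}\,n^{1-\alpha_j}\,q_j^{\theta\alpha_j}\Big).$$
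*For lines, the $j$-th summand is $|P|^{2/(j+1)}n^{(j-1)/(j+1)}q_j^{1/(j+1)}$.*

Since $q_j\le E_j\mathcal D_j$, these theorems strengthen Walsh's bounds for curves of bounded degree, in the stated characteristics. The degrees $E_j$ are explicit, but the multiplicative constants come from a compactness argument. We do not claim that the dependence on large $r$ in Theorem 1 is optimal.

### Method

We start from the way Bauer and Rams [BR], following Salmon, Clebsch and Segre, count lines on a surface $X$. They express high-order contact by forms in a point and a direction. These forms have degree $O(\deg X)$ in the point and bounded degree in the direction. They eliminate the direction, while keeping track of how many flecnodal directions there are along each line. A line carrying a second such direction is a multiple component of the flecnodal divisor. A reduced line meets only $O(\deg X)$ others.

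We carry out this elimination along a finite set of curves in any dimension, and study the span of the flecnodal directions. If the span is one-dimensional, some curve meets the others in few points. If it is larger, we show that it integrates to a variety of bounded degree.

The proof also uses Tanaka's symbol algebra of a distribution and the Wronskian construction of first integrals (Lagutinskii, Pereira). Lemma 5 is an infinitesimal analogue of the degree bounds of Campana, Nadel and Kollár–Miyaoka–Mori for varieties connected by chains of curves. Section 4 borrows the differentiation trick from the joints problem, and Walsh's idea of splitting a family of curves by a polynomial.

## 2. The structure theorem

Implied constants depend only on $d$ and $e$ unless stated otherwise. We use two standard facts.

**Bézout.** A polynomial of degree at most $t$ that does not vanish identically on a curve has at most $et$ zeros on it, counted with multiplicity on the normalization.

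**Definability.** A variety of degree at most $E$ is cut out by polynomials of degree at most $E$. For polynomials of bounded degree, the condition that their zero set be a variety of dimension $j$ and degree at most $E$ is first-order in the coefficients, uniformly over all algebraically closed fields (see [DS] and [EGA, §9]). By quantifier elimination, every first-order condition is a Boolean combination of polynomial equations with integer coefficients.

Call a set $L$ of curves *$(m,D)$-confined* if there are $d-m$ polynomials of degree at most $D$ that vanish on all curves of $L$, and whose gradients are linearly independent at a general point of each curve of $L$.

Call $L'\subset L$ *$s$-detached in $L$* if each curve of $L'$ meets the union of the curves of $L\setminus L'$ in at most $s$ points.

**Theorem 3.** *There is $C_0=C_0(d,e)$ with the following property. Let $1\le m\le d$ and $D\ge1$, and let $p=0$ or $p>C_0D$. Every nonempty finite $(m,D)$-confined set of curves has a nonempty $C_0D$-detached subset whose curves lie in one small variety of dimension at most $m$.*

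## 3. Proof of Theorem 3

Suppose the theorem fails. Then for some fixed $m$ and every positive integer $\nu$ there is a counterexample $(K_\nu,D_\nu,L_\nu)$ with $C_0=\nu$. Fix a nonprincipal ultrafilter on the positive integers. "For most $\nu$" means for all $\nu$ in some member of the ultrafilter.

### 3.1. A field of functions of degree $O(D_\nu)$

Let $R$ be the ring of sequences $f=(f_\nu)$ with $f_\nu\in K_\nu[x_1,\dots,x_d]$ and $\sup_\nu\deg f_\nu/D_\nu<\infty$. Two sequences are identified if they agree for most $\nu$. Partial derivatives act on $R$ termwise. The ring $R$ is a domain, and it contains the ultraproduct of the $K_\nu$, which is a field of characteristic zero.

Let $\mathfrak a\subset R$ consist of those $f$ such that, for most $\nu$, the polynomial $f_\nu$ vanishes on every curve of $L_\nu$. This is a proper radical ideal. Choose a prime $\mathfrak p$ minimal over $\mathfrak a$, and put
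$$F=R_{\mathfrak p}/\mathfrak pR_{\mathfrak p}.$$
This field has characteristic zero. Because $\mathfrak a$ is radical and $\mathfrak p$ is minimal over it, we have $\mathfrak pR_{\mathfrak p}=\mathfrak aR_{\mathfrak p}$. So for each $f\in\mathfrak p$ there is $g\notin\mathfrak p$ with $fg\in\mathfrak a$.

Say that a property holds for *almost all curves* if there is $g\in R\setminus\mathfrak p$ such that, for most $\nu$, it holds for every $\gamma\in L_\nu$ with $g_\nu|_\gamma\ne0$. We call $g$ a *witness*. Such curves $\gamma$ exist for most $\nu$, since $g\notin\mathfrak a$. Finitely many properties of this kind hold simultaneously, since we may multiply their witnesses.

An element of $R_{\mathfrak p}$ restricts to a rational function on almost all curves. The restriction is zero for almost all curves if the element lies in $\mathfrak pR_{\mathfrak p}$, and is nonzero for almost all curves otherwise. For $\varphi\in F$ we may therefore write $\varphi|_\gamma\in K_\nu(\gamma)$, using any lift of $\varphi$. We obtain the following principle.

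> **Specialization.** Any finite list of polynomial equations and inequations satisfied by elements of $F$ is satisfied by their restrictions to almost all curves.

### 3.2. The tangent distribution

Let
$$\Theta=\{a\in F^d:\ a\cdot\nabla f=0\text{ in }F\text{ for all }f\in\mathfrak p\}.$$
For $a\in\Theta$, the map $\varphi\mapsto a\cdot\nabla\varphi$ from $R_{\mathfrak p}$ to $F$ descends to a derivation of $F$, which we also call $a$. The commutator of $a,b\in\Theta$ is given in the same way by the vector $a(b)-b(a)$. Hence $\Theta$ is closed under brackets.

The $d-m$ confining polynomials define elements of $\mathfrak a$. Their gradients are independent over $F$, since otherwise all maximal minors would vanish on almost all curves. Thus $\dim_F\Theta\le m$.

For each $\gamma\in L_\nu$, choose a nonzero $K_\nu$-derivation $\partial$ of $K_\nu(\gamma)$. Put $\tau_\gamma=(\partial x_1,\dots,\partial x_d)\neq0$. Define subspaces of $F^d$ by
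$$\Lambda=\{\omega:\ \omega|_\gamma\cdot\tau_\gamma=0\text{ for almost all }\gamma\},\qquad T=\Lambda^\perp .$$
Since $\tau_\gamma\ne0$, we have $T\ne0$. Each $f\in\mathfrak p$ vanishes on almost all curves, so $\nabla f\in\Lambda$. Therefore $T\subset\Theta$.

Choose a basis $a_1,\dots,a_\rho$ of $T$, extend it to a basis of $F^d$, and let $\omega_1,\dots,\omega_d$ be the dual basis. Then $\omega_i\in\Lambda$ for $i>\rho$. Put $\zeta_i=\omega_i|_\gamma\cdot\tau_\gamma$. For almost all curves we have $\tau_\gamma=\sum_{i\le\rho}\zeta_i\,a_i|_\gamma$. For each $\varphi\in F$, the chain rule gives
$$\partial(\varphi|_\gamma)=\sum_{i=1}^{\rho}\zeta_i\,(a_i\varphi)|_\gamma\qquad\text{for almost all }\gamma. \tag{1}$$

Let $k\subset F$ be the subfield annihilated by $T$. We claim that
$$\text{each }\varphi\in k\text{ is constant on almost all curves.} \tag{2}$$
The constant may depend on the curve. By (1), $\partial(\varphi|_\gamma)=0$, which suffices when $K_\nu$ has characteristic zero. In characteristic $p$, a nonconstant function killed by $\partial$ is a $p$-th power. It then has degree at least $p>\nu D_\nu$ as a map to $\mathbb P^1$. But $\varphi|_\gamma$ has degree $O_\varphi(D_\nu)$ by Bézout. This is impossible for large $\nu$, which proves (2).

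### 3.3. Symbols

Put $T_0=0$, $T_1=T$ and $T_{i+1}=T_i+\operatorname{span}_F[T,T_i]$. These spaces stabilize at some $T_\infty\subset\Theta$. Let
$$j=\dim_FT_\infty,\qquad 1\le j\le m .$$
The Jacobi identity gives $[T_i,T_l]\subset T_{i+l}$. Since $[a,\varphi b]=\varphi[a,b]+a(\varphi)b$, the bracket induced on
$$\mathfrak g=\bigoplus_{i\ge1}T_i/T_{i-1}$$
is $F$-bilinear. So $\mathfrak g$ is a graded Lie algebra of dimension $j$, generated by $\mathfrak g_1=T$.

Fix an integer $t\ge1$. Let $w\in F^N$ be the vector of all monomials of degree at most $t$ in $x_1,\dots,x_d\in F$. Derivations act on $F^N$ entrywise. For a word $J=(i_1,\dots,i_l)$ in the letters $1,\dots,\rho$, write $a_J=a_{i_1}\cdots a_{i_l}$ and $z_J=z_{i_1}\cdots z_{i_l}$. Put $M_{-1}=0$ and
$$M_l=\operatorname{span}_F\{a_Jw:|J|\le l\},\qquad M=\bigcup_lM_l,\qquad \operatorname{gr}M=\bigoplus_{l\ge0}M_l/M_{l-1}.$$
Then $T_iM_l\subset M_{i+l}$. By the Leibniz rule, the induced action of $\mathfrak g$ on $\operatorname{gr}M$ is $F$-bilinear. This finite-dimensional module is generated by the class $u$ of $w$. Every element of $\mathfrak g$ acts nilpotently, because it raises degrees.

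From now on we extend scalars in $\mathfrak g$ and $\operatorname{gr}M$ to an algebraic closure $\overline F$.

### 3.4. Eliminating the direction

Put $h=et$. Call $v\in\mathfrak g_1$ a *flecnodal direction* if $v^{h+1}u=0$.

**Lemma 4.** *The flecnodal directions span $\mathfrak g_1$.*

*Proof.* Let $c$ run through a basis of the annihilator $M_h^\perp\subset F^N$. Consider the contact forms
$$\Phi_c(z)=\sum_{|J|=h+1}z_J\;c\cdot a_Jw\ \in F[z_1,\dots,z_\rho].$$
The vector $\sum z_ia_i$ is flecnodal exactly when all $\Phi_c(z)$ vanish.

We first show that $\Phi_c|_\gamma(\zeta)=0$ for almost all $\gamma$. Apply (1) to the finitely many entries of the vectors $a_Jw$ with $|J|\le h$. By induction on $l\le h+1$, the vector $\partial^l(w|_\gamma)$ equals $\sum_{|J|=l}\zeta_J(a_Jw)|_\gamma$ plus a $K_\nu(\gamma)$-linear combination of the $(a_Jw)|_\gamma$ with $|J|<l$. Hence, on almost all curves,
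$$c\cdot\partial^lw=0\quad(0\le l\le h),\qquad c\cdot\partial^{h+1}w=\Phi_c(\zeta). \tag{3}$$

Take a general point $y\in\gamma$. Then $\gamma$ is smooth at $y$, the derivation $\partial$ is regular and nonzero at $y$, and $c|_\gamma$ is regular at $y$. Freeze the coefficients at $y$ to obtain the polynomial $Q_y(X)=c(y)\cdot w(X)$, of degree at most $t$. By (3), $(\partial^lQ_y)(y)=0$ for $l\le h$.

For most $\nu$ the characteristic is zero or exceeds $h$. So $Q_y|_\gamma$ vanishes to order greater than $h=et$ at $y$. By Bézout it vanishes identically, and thus $(\partial^{h+1}Q_y)(y)=0$. Since $y$ is general, (3) gives $\Phi_c|_\gamma(\zeta)=0$.

Now suppose that the common zeros of the $\Phi_c$ do not span $\overline F^\rho$. Their span is Galois-stable, hence defined over $F$. So some nonzero linear form $\lambda(z)=\sum\lambda_iz_i$ over $F$ vanishes on them. By the Nullstellensatz, a power of $\lambda$ lies in the ideal of $F[z]$ generated by the $\Phi_c$.

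Specializing this identity gives $\lambda|_\gamma(\zeta)=0$ for almost all $\gamma$. This says that $\sum\lambda_i\omega_i\in\Lambda$. Pairing with $a_i\in\Lambda^\perp$ gives $\lambda_i=0$ for every $i$, a contradiction. ∎

### 3.5. A growth bound

**Lemma 5.** $\dim_FM\le(c_jet+1)^j$.

*Proof.* For $y\in\mathfrak g$, let $\delta(y)$ be the largest $l$ with $y^lu\ne0$. Equivalently, $\delta(y)$ is the degree in $s$ of $\exp(sy)u$. We construct a basis of $\mathfrak g$ on which $\delta\le c_jh$.

Start with a basis of $\mathfrak g_1$ consisting of flecnodal directions, on which $\delta\le h$. If $\rho=1$, then $T_\infty=T$ and the basis is complete. Assume $\rho\ge2$. Then $\mathfrak g$ is concentrated in degrees at most $j-1$, so $(\operatorname{ad}y)^{j-1}=0$ for all $y\in\mathfrak g$.

Suppose that the vectors chosen so far span $S\ne\mathfrak g$. Since $\mathfrak g_1$ generates $\mathfrak g$, there are an initial basis vector $v$ and a chosen vector $y$ with $[v,y]\notin S$. Then
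$$y'=\exp(\sigma\operatorname{ad}v)\,y\notin S$$
for some $\sigma\in\overline F$. We have
$$\exp(sy')u=\exp(\sigma v)\exp(sy)\exp(-\sigma v)u .$$
The vector $\exp(-\sigma v)u$ is a combination of the $v^lu$ with $l\le h$. Moreover,
$$\exp(sy)\,v^lu=\big(\exp(s\operatorname{ad}y)v\big)^l\exp(sy)u$$
has degree at most $l(j-2)+\delta(y)$ in $s$. Hence $\delta(y')\le\delta(y)+(j-2)h$. Add $y'$ to the chosen vectors.

After at most $j-2$ steps we have a basis $y_1,\dots,y_j$ with
$$\delta(y_i)\le\big(1+(j-2)^2\big)h\le c_jh.$$

Finally, filter the cyclic module $\operatorname{gr}M=U(\mathfrak g)u$ by the Poincaré–Birkhoff–Witt filtration. The associated graded module is cyclic over the commutative polynomial ring $\overline F[y_1,\dots,y_j]$. Its generator is killed by each $y_i^{\delta(y_i)+1}$. Its dimension is therefore at most $\prod_i(\delta(y_i)+1)\le(c_jh+1)^j$. ∎

### 3.6. The small variety

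The space $M$ is stable under $T$, and by the Leibniz rule so is $M^\perp$. Take the reduced row echelon basis of $M^\perp$. Applying $a\in T$ to a basis vector gives a vector of $M^\perp$ whose pivot entries are all zero, so that vector is zero. Thus this basis has entries in $k$.

The basis gives $N-\dim_FM$ independent $k$-linear relations among the entries of $w$. By Lemma 5, for every $t\ge1$,
$$\dim_k\operatorname{span}_k\{x^\alpha:|\alpha|\le t\}\le(c_jet+1)^j. \tag{4}$$
Note that $k$ and $j$ do not depend on $t$.

Let $\mathfrak q$ be the kernel of the map $k[X_1,\dots,X_d]\to F$ given by $X_i\mapsto x_i$. Since $k$ is a field of constants in characteristic zero, it is algebraically closed in $F$. So $\mathfrak q$ defines a geometrically integral variety $Y$. The left side of (4) is its affine Hilbert function.

Every $a\in T_\infty$ kills $k$, so $a\cdot\nabla H(x)=0$ for all $H\in\mathfrak q$. Thus the tangent space of $Y$ at its generic point $x$ contains $T_\infty$, and $\dim Y\ge j$. Letting $t\to\infty$ in (4) gives
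$$\dim Y=j,\qquad \deg Y\le j!\,(c_je)^j=E_j .$$

Choose finitely many generators of $\mathfrak q$, and let $b$ be the tuple of their coefficients. By (2), $b$ restricts on almost all curves $\gamma$ to a constant tuple $b(\gamma)$ with entries in $K_\nu$. By definability and specialization, for almost all $\gamma$ the equations with coefficients $b(\gamma)$ define a small $j$-dimensional variety $Y_{b(\gamma)}$ containing $\gamma$.

Choose a witness $g$ for these statements which is also a common denominator for the lifts of $b$. Write $b=f/g$, where $f$ is a tuple in $R$. For most $\nu$, we can pick $\gamma_0\in L_\nu$ with $g_\nu|_{\gamma_0}\ne0$ and define
$$L'=\{\gamma\in L_\nu:\ g_\nu|_\gamma\ne0,\ b(\gamma)=b(\gamma_0)\}.$$
This set is nonempty, and its curves lie in $Y_{b(\gamma_0)}$.

Suppose that $\gamma\in L'$ meets $\gamma'\in L_\nu$ at a point $y$ with $g_\nu(y)\ne0$. Then $g_\nu|_{\gamma'}\neq0$ and
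$$b(\gamma')=f_\nu(y)/g_\nu(y)=b(\gamma),$$
so $\gamma'\in L'$. By Bézout, $L'$ is therefore $(e\deg g_\nu)$-detached. For most $\nu$ we have $e\deg g_\nu\le\nu D_\nu$. This contradicts the choice of $L_\nu$ and proves Theorem 3. ∎

## 4. Replacing a hypersurface by small varieties

Let $Y$ be a small variety of dimension $j\ge2$. Let $\pi:K^d\to K^j$ be a linear map that is finite on $Y$, as a general linear map is. A *wall of degree at most $D$* in $Y$ is a set
$$W=\{y\in Y:G(\pi(y))=0\},$$
where $G$ is a nonzero polynomial of degree at most $D$.

**Proposition 6.** *There is $C_1=C_1(d,e)$ with the following property. Let $W\subset Y$ be a wall of degree at most $D$, where $D\ge1$, and let $p=0$ or $p>C_1D$. Let $P\subset W$ be finite, and let $L$ be a finite set of curves in $Y$. Then there are disjoint sets $P_i\subset P$ and disjoint sets $L_i\subset L$ such that each $L_i$ lies in a small variety of dimension less than $j$, and*
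$$I(P,L)\le\sum_iI(P_i,L_i)+C_1D|L| .$$

*Proof.* A curve not contained in $W$ contributes at most $eD$ incidences. So we may assume that all curves lie in $W$.

Choose coordinates with $\pi=(x_1,\dots,x_j)$. For $i>j$, the projection of $Y$ to the coordinates $x_1,\dots,x_j,x_i$ is a hypersurface of degree at most $E_j$. Since $\pi|_Y$ is finite, its equation $H_i$ can be taken monic in $x_i$.

We claim that every nonempty $L^*\subset L$ has a nonempty $O(D)$-detached subset lying in a small variety of dimension less than $j$.

By the assumption on $p$, some sequence of partial differentiations turns $G$ into a nonzero constant. Let $G'$ be the last polynomial in this sequence that vanishes on all curves of $L^*$. Keep only the curves on which the next derivative is not identically zero. At least one curve remains.

Repeat this on the remaining curves for $H_{j+1},\dots,H_d$ in turn, differentiating $H_i$ only with respect to $x_i$. We obtain a nonempty set $L^{**}$ and polynomials $G',H'_{j+1},\dots,H'_d$ vanishing on its curves.

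The Jacobian matrix of these polynomials has a triangular maximal minor. Its determinant $g$ is the product of the selected next derivatives, and $g$ is not identically zero on any curve of $L^{**}$. So $L^{**}$ is $(j-1,O(D))$-confined. Every discarded curve lies in the zero set of $g$, and $\deg g=O(D)$. So $L^{**}$ is $O(D)$-detached in $L^*$.

Now apply Theorem 3 to $L^{**}$. The resulting subset is $O(D)$-detached in $L^{**}$, hence also in $L^*$. This proves the claim.

Applying the claim repeatedly, we partition $L$ into sets $L_1,L_2,\dots$ such that each $L_i$ lies in a small variety of dimension less than $j$ and is $O(D)$-detached in $L_i\cup L_{i+1}\cup\cdots$. Put a point of $P$ into $P_i$ if $i$ is the largest index for which the point lies on a curve of $L_i$. If $\gamma\in L_i$, every point of $(P\setminus P_i)\cap\gamma$ lies on a curve of a later set. There are $O(D)$ such points on $\gamma$. ∎

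## 5. The incidence bounds

**Proposition 7.** *There is $C_2=C_2(d,e)\ge1$ with the following property. Let $A,D\ge1$, and suppose that $q_j\le AD^{j-1}$ for $2\le j\le d$. Let $p=0$ or $p>C_2D$, and let $P\subset K^d$ be finite.*

*(a) If $A=1$, then $I(P,L)\le|P|+C_2D|L|$.*

*(b) In general, $I(P,L)\le C_2(A|P|+D|L|)$.*

*(c) Under the hypotheses of Theorem 2, $I(P,L)=O_{d,e,\kappa,\mu}(A^{\theta}|P|+D|L|)$.*

*Proof.* We prove each estimate, by induction on $j$, for all subsets of $P$ and all subsets $L'\subset L$ lying in a small variety $Y$ of dimension $j$. The case $Y=K^d$ is the proposition. The constants may grow with $j$, except that the coefficient of $|P|$ in (a) stays equal to $1$.

If $j=1$, then $|L'|\le1$ and $I(P,L')\le|P|$. Let $j\ge2$, and discard the points outside $Y$. Proposition 6 and the induction hypothesis give the following.

> $(*)$ The desired estimate holds for $I(S,L')$ whenever $S\subset P$ lies in a wall of degree $O(D)$ in $Y$.

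Suppose first that $Y$ is not doubly ruled. Let $B$ be the set of points lying on two distinct curves contained in $Y$. By definability, $B$ is constructible, and $\pi(B)$ is a Boolean combination of $O(1)$ equations of degree $O(1)$. Since $B$ is not dense in $Y$, the set $\pi(B)$ is not dense in $K^j$. It therefore lies in the zero set of the product of the nonzero polynomials in that combination.

So $B$ lies in a wall of degree $O(1)$. Points off this wall contribute at most one incidence each, and $(*)$ handles the rest.

We may now assume that $Y$ is doubly ruled, so that
$$|L'|\le AD^{j-1}. \tag{5}$$

*Part (a).* Consider polynomials $G$ of degree at most $s$ in $j$ variables. Vanishing of $G\circ\pi$ on a curve imposes at most $es+1$ linear conditions on $G$. By (5), we have $\binom{s+j}{j}>(es+1)|L'|$ for some $s=O(D)$. So all curves of $L'$ lie in a wall of degree $O(D)$, and $(*)$ applies.

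*Part (b).* Split $P$ into groups of $\lceil D^j\rceil$ points and at most one smaller group. By interpolation, each group $S$ lies in a wall of degree $O(D)$. Hence $I(S,L')=O(A|S|+D|L'|)$ by $(*)$. For a full group, (5) gives $D|L'|\le A|S|$. Summing over the groups proves (b).

*Part (c).* Here constants may also depend on $\kappa$ and $\mu$. Choose $\pi$ real, finite on $Y$ and injective on $P$. This is possible because real matrices are Zariski dense.

By polynomial partitioning [GK, Theorem 4.1], there is a nonzero real polynomial $G$ of degree $O(D)$ such that the complement of its zero set in $\mathbb R^j$ is a disjoint union of $O(D^j)$ open sets, each containing $O(|P|/D^j)$ points of $\pi(P)$. Call their preimages in $\mathbb R^d$ *cells*. The points on the wall defined by $G$ are handled by $(*)$.

The real points of a curve form a semialgebraic set of bounded complexity and dimension at most one, hence a union of $O(1)$ points and arcs. A curve not contained in the wall meets the wall in $O(D)$ points, so it meets $O(D)$ cells. A curve contained in the wall meets no cell.

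Let $n_\Omega$ be the number of curves of $L'$ meeting the cell $\Omega$. Then $\sum n_\Omega=O(D|L'|)$. By the Kővári–Sós–Turán theorem, $\Omega$ contributes $O(|P\cap\Omega|\,n_\Omega^{\theta}+n_\Omega)$ incidences. By Hölder's inequality and (5), the total over all cells is
$$O\Big(\frac{|P|}{D^j}\,D^{j(1-\theta)}(D|L'|)^{\theta}+D|L'|\Big)=O\big(A^\theta|P|+D|L'|\big).$$
This completes the induction. ∎

**Proof of Theorem 1.** Put $P=P_r(L)$ and $D'=2C_2D$. Then $q_j\le\frac{r}{2C_2}(D')^{j-1}$ for $2\le j\le d$. If $r\ge2C_2$, apply Proposition 7(b) with $D'$ and $A=r/(2C_2)$. Otherwise apply Proposition 7(a) with $D'$. Since $r\ge2$, both cases give
$$r|P|\le I(P,L)\le\tfrac r2|P|+C_2D'n .$$
This proves the first assertion, with $C=\max\{4C_2^2,\,2eC_2^2\}$, whenever $p=0$ or $p>2C_2^2D$.

It remains to count points of $\mathbb F_p^d$ when $0<p\le2C_2^2D$. Some coordinate is nonconstant on any given curve, so by Bézout the curve contains at most $ep$ such points. Hence
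$$r\,|P_r(L)\cap\mathbb F_p^d|\le epn\le CDn .\qquad∎$$

**Proof of Theorem 2.** Take
$$D=\max\Big\{1,\max_j\big(|P|q_j^\theta/n\big)^{\alpha_j}\Big\},\qquad A=\max\Big\{1,\max_jq_j/D^{j-1}\Big\}.$$
For each $j$, the choice of $D$ gives $|P|(q_j/D^{j-1})^\theta\le nD$. Hence $A^\theta|P|\le|P|+nD$. Proposition 7(c) now gives $I(P,L)=O(|P|+nD)$, which is the stated bound. ∎
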